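\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\dr}{^{\mathrm{dr}}}
\newcommand{\om}{\omega}
\newcommand{\omb}{\bar\omega}

\begin{document}

\title{\bf Current large deviations of the non-compact XXZ spin chain\\ and of the asymmetric exclusion process}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
The non-compact spin $s$ XXZ chain generates the q-Hahn zero range process. Tilting the process by its current twists the chain and makes the Bethe roots complex. We prove that the roots which give the leading eigenvalue condense on an analytic arc, for every spin, every $0<q<1$, every density and every twist between the two stochastic points. This determines the complete rate function of the current on a large ring through a linear integral equation, together with the $1/N$ correction to the eigenvalue. The proof also covers the partially asymmetric exclusion process. There it establishes the complex root distribution that has been assumed for the ferroelectric six-vertex model in a field since the work of Sutherland, Yang and Yang.
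\end{abstract}

\tableofcontents

\section{Introduction}

Integrable spin chains are a main source of exact results on systems far from equilibrium. The spin $\frac12$ XXZ chain generates the asymmetric simple exclusion process (ASEP), see \cite{GS}. Frassek \cite{Frassek} showed that the non-compact spin $s$ XXZ chain generates the q-Hahn zero range process of \cite{SW,Pov,BC}, in which any number of particles may share a site and jump together. He proposed to use this identification to study the process with the Bethe ansatz methods of the chain.

On a ring, the basic quantity for these methods is the large deviation function of the current. It is the Legendre transform of the largest eigenvalue of a tilted Markov generator, which is the Hamiltonian with a non-unitary twist. The Bethe equations are easy to write down. The difficulty is to solve them when the number of particles is proportional to the length.

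Without twist the roots of the ground state are real. Their analysis goes back to Yang and Yang \cite{YY}, and condensation has been proven for the spin $\frac12$ chain and the symmetric six-vertex model in \cite{Koz,DKKMT}. With twist the roots are complex. Sutherland, Yang and Yang \cite{SYY} obtained the free energy of the six-vertex model in a field under the hypothesis that they fill a curve. The same hypothesis underlies the later studies \cite{Nolden,BS,NK,RS}. It can be checked when the Bethe equations decouple, as they do for the totally asymmetric exclusion process \cite{DL} and the five-vertex model \cite{dGKW}. For the coupled equations there are expansions around zero tilt \cite{LK,Prolhac,TP}, which describe fluctuations close to the typical current. To our knowledge, neither the condensation nor the resulting eigenvalue has been proven for coupled equations when both the density and the tilt are of order one.

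Here we prove both, for the q-Hahn process and for the ASEP. The main obstacle is geometric. The scattering kernel has poles at a fixed distance, so the curve of roots must be shown to avoid its own translate by that distance. We first solve the integral equation on a straight segment, where the kernel is positive. The monotone dependence on the endpoint of the segment, together with the maximum principle, then produces the true curve and separates it from its translate.

Section~\ref{sec:gen} introduces the tilted generators and their Bethe equations, and Section~\ref{sec:res} states the results. We construct the curve in Section~\ref{sec:arc} and return to the finite chain in Section~\ref{sec:fin}. Limiting cases are treated in Section~\ref{sec:lim}, and Section~\ref{sec:conc} concludes. Appendix~\ref{app} verifies the Bethe ansatz in our conventions.

\section{Tilted generators and Bethe equations}\label{sec:gen}

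Throughout, $n$ particles move on a ring of $N$ sites. We fix $0<q<1$ and $s>0$ and write
\begin{equation}
\gamma=q^2=e^{-\eta}\,,\qquad \mu=q^{4s}\,,\qquad a=\sqrt\mu=e^{-h_0}\,.
\end{equation}
In the q-Hahn process a site with $m$ particles sends $k$ of them to the right at rate $c_+\mu^{k-1}\phi(m,k)$ and to the left at rate $c_-\mu^{-1}\phi(m,k)$, where
\begin{equation}
\phi(m,k)=\frac{1}{1-\gamma^k}\,\frac{(\gamma;\gamma)_m(\mu;\gamma)_{m-k}}{(\gamma;\gamma)_{m-k}(\mu;\gamma)_m}\,,\qquad (x;\gamma)_m=\prod_{l=0}^{m-1}(1-x\gamma^l)\,.
\end{equation}
The weights $c_\pm\ge0$ are arbitrary but not both zero. The choice $c_+=c_-=1$ gives the XXZ chain of \cite{Frassek}. In the ASEP a particle jumps to an empty neighbouring site at rate $1$ to the right and at rate $\gamma$ to the left.

For either process let $Y_t$ be the total displacement of all particles up to time $t$, counted to the right. Then
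\begin{equation}
E_{N,n}(\lambda)=\lim_{t\to\infty}\frac1t\log\mathbb E\,e^{\lambda Y_t}
\end{equation}
is the Perron eigenvalue of the matrix $\mathcal L_\lambda$ obtained from the generator by multiplying each jump rate with $e^{\lambda\cdot\text{displacement}}$. This matrix is irreducible, so the eigenvalue is simple and real-analytic in the parameters.

For the q-Hahn process put $h=\lambda-h_0$ and $\alpha(m)=\sum_{l=0}^{m-1}\gamma^l/(1-\mu\gamma^l)$. The total rates out of a site are $c_+\alpha(m)$ and $c_-(\alpha(m)+m/\mu)$, see \cite{Frassek}. Hence
\begin{equation}\label{eq:LQ}
\mathcal L_\lambda=\frac{c_+}{1-\mu}\Big(\frac{Q_+}{a}-n\Big)+\frac{c_-}{1-\mu}\Big(\frac{Q_-}{a}-\frac n\mu\Big)\,.
\end{equation}
Here $Q_\pm$ has the diagonal entries $\sum_x a\,[m_x-(1-\mu)\alpha(m_x)]$, and it moves $k$ of $m$ particles to the right ($+$) or left ($-$) with weight $(1-\mu)a^{k-1}\phi(m,k)e^{\pm hk}$. For $c_\pm=1$ the periodic spin chain sits at $h=0$, and the two stochastic points are $h=\pm h_0$.

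The two models will be treated together, using the following data. We write $u=e^v$.
\begin{equation}\label{eq:table}
\renewcommand{\arraystretch}{2}
\begin{array}{c|c|c}
&\text{q-Hahn}&\text{ASEP}\\\hline
h&\lambda-h_0&\lambda\\
z(u)&\dfrac{u+a}{1+au}&\dfrac{1-\gamma u}{1-u}\\
\varepsilon(v)&\dfrac1\mu\Big(\dfrac{c_+au}{1+au}-\dfrac{c_-u}{u+a}\Big)&\dfrac{(1-\gamma)^2u}{(1-u)(1-\gamma u)}\\
\mathcal S&\{0<\im v<\pi\}&\{0<\im v<\pi,\ \re v<0\}\\
\mathcal T&(0,\infty)\times(-h_0,h_0)&(0,\tfrac12)\times(0,\infty)
\end{array}
\end{equation}
The momentum, the scattering phase and the scattering kernel are
\begin{equation}
p(v)=\log z(e^v)\,,\qquad \Theta(v)=\log\frac{e^v-\gamma}{1-\gamma e^v}\,,\qquad K(v)=\Theta'(v)=\frac{\sinh\eta}{\cosh\eta-\cosh v}\,.
\end{equation}
We take $p$ real on the negative real axis and $\Theta(0)=0$. The kernel is even, with poles at $\pm\eta+2\pi i\mathbb Z$ and residues $\mp1$. We study the Bethe equations
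\begin{equation}\label{eq:bae}
p(v_j)-h+\frac1N\sum_{l=1}^n\Theta(v_j-v_l)=2\pi i\,\xi_j\,,\qquad \xi_j=\frac1N\Big(j-\frac{n+1}2\Big)\,,\qquad j=1,\dots,n\,.
\end{equation}

\begin{lemma}[\cite{GS,Pov,BC}]\label{lem:bethe}
Let $v_1,\dots,v_n$ solve \eqref{eq:bae} with distinct $u_j=e^{v_j}$, and put $z_j=z(u_j)$. For ordered particle positions $x_1\le\dots\le x_n$ define
\begin{equation}\label{eq:psi}
\Psi(x)=\sum_{\pi\in S_n}\prod_{i<j}\frac{u_{\pi(j)}-\gamma u_{\pi(i)}}{u_{\pi(j)}-u_{\pi(i)}}\prod_{i=1}^n z_{\pi(i)}^{x_i}\,,\qquad \psi(x)=e^{-h\sum_ix_i}\Psi(x)\,.
\end{equation}
Then $\psi$ is a function of the configuration on the ring, and $\mathcal L_\lambda\psi=\sum_j\varepsilon(v_j)\psi$. For the q-Hahn process one also has $Q_\pm\psi=\sum_jz_j^{\pm1}\psi$.
\end{lemma}

The lemma does not say that a solution exists, nor which eigenvalue it describes.

\section{The leading eigenvalue and the rate function}\label{sec:res}

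Fix a point $\om=r+ib\in\mathcal S$ and let $S$ be the vertical segment from $\omb$ to $\om$. For a contour $C$ with these endpoints put
\begin{equation}
(K_Cf)(v)=\frac1{2\pi i}\int_CK(v-v')f(v')\,dv'\,.
\end{equation}
The function $K(i\theta)$ is a Poisson kernel and $b<\pi$. So on $S$ the operator $K_S$ is positive, with norm smaller than one in the supremum norm. We define the dressing $f\dr=(1-K_S)^{-1}f$, and extend it off $S$ by $f\dr=f+K_Sf\dr$. Let
\begin{equation}\label{eq:defs}
\sigma=(p')\dr\,,\qquad\tau=1\dr\,,\qquad \rho(\om)=\frac1{2\pi i}\int_S\sigma\,dv\,,
\end{equation}
and introduce the counting function
\begin{equation}\label{eq:F}
F(v)=p(v)-h(\om)+\frac1{2\pi i}\int_S\Theta(v-v')\sigma(v')\,dv'\,,
\end{equation}
where the real number $h(\om)$ is fixed by $\re F(\om)=0$. Then $F'=\sigma$, $F(\bar v)=\overline{F(v)}$ and $F(\om)=i\pi\rho$. Finally let
\begin{equation}\label{eq:ej}
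e(\om)=\frac1{2\pi i}\int_S\varepsilon\,\sigma\,dv\,,\qquad j(\om)=\frac1{2\pi i}\int_S\varepsilon'\,\tau\,dv\,,\qquad \mathsf v(\om)=\im\frac{(\varepsilon')\dr(\om)}{\sigma(\om)}\,.
\end{equation}
These quantities are real and real-analytic in $(r,b)$.

\begin{theorem}\label{thm:main}
The following holds for the q-Hahn process and for the ASEP.
\begin{enumerate}
\item[(i)] The map $\om\mapsto(\rho,h)$ is a real-analytic diffeomorphism from $\mathcal S$ onto $\mathcal T$.
\item[(ii)] There is an analytic arc $\Gamma$ from $\omb$ to $\om$ along which $F$ continues analytically, with $F'\neq0$, and which is mapped bijectively onto $[-i\pi\rho,i\pi\rho]$. It lies in $|\im v|\le b$ and does not meet $\Gamma\pm\eta$.
\item[(iii)] Let $(n/N,h)$ lie in a compact subset of $\mathcal T$ and let $\om$ be the corresponding point. For large $N$ the equations \eqref{eq:bae} have a solution
\begin{equation}
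v_j=(F|_\Gamma)^{-1}(2\pi i\xi_j)+O(N^{-2})\,.
\end{equation}
This solution gives the Perron eigenvalue, and uniformly on the compact set
\begin{equation}\label{eq:E}
E_{N,n}(\lambda)=\sum_{j=1}^n\varepsilon(v_j)=N\,e(\om)+\frac{\pi\,\mathsf v(\om)}{6N}+O(N^{-3})\,.
\end{equation}
\end{enumerate}
\end{theorem}

In (iii) the branch of $\Theta(v-v')$ is the one that is continuous on $\Gamma\times\Gamma$ and vanishes on the diagonal. The correction in \eqref{eq:E} has the form predicted by conformal invariance with central charge one, cf.~\cite{NK}. The ASEP has the same Bethe equations as the six-vertex model with $\Delta=\frac12(q+q^{-1})>1$ in a field. So the theorem proves the hypothesis of \cite{SYY,BS} in the ferroelectric regime, away from half filling.

Write $e_\rho(\lambda)$ for $e(\om)$ as a function of density and tilt. For fixed $N$ and $n$, the current per site $Y_t/(Nt)$ obeys a large deviation principle as $t\to\infty$, with probabilities of order $e^{-tNI_N(j)}$. The rate function is $I_N(j)=\sup_\lambda\big(\lambda j-E_{N,n}(\lambda)/N\big)$, see \cite[Section 3.1]{DZ}.

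\begin{corollary}\label{cor:qhahn}
Consider the q-Hahn process with $c_\pm>0$, and let $n/N\to\rho\in(0,\infty)$. Then $E_{N,n}(\lambda)/N$ tends to $e_\rho(\lambda)$ for $0<\lambda<2h_0$ and to $+\infty$ for $\lambda\notin[0,2h_0]$. For every real $j$,
\begin{equation}\label{eq:I}
\lim_{N\to\infty}I_N(j)=I(j)=\sup_{0<\lambda<2h_0}\big(\lambda j-e_\rho(\lambda)\big)\,.
\end{equation}
On the curve $\rho(\om)=\rho$ one has $I(j(\om))=(h(\om)+h_0)\,j(\om)-e(\om)$. The function $I$ vanishes exactly for $j\le\bar\jmath$, where $\bar\jmath$ is the stationary current \eqref{eq:stat}.
\end{corollary}

\begin{corollary}\label{cor:asep}
Consider the ASEP and let $n/N\to\rho\in(0,1)$. Then $E_{N,n}(\lambda)/N$ converges for every real $\lambda$. The limit is invariant under $\rho\to1-\rho$ and under $\lambda\to-\eta-\lambda$, and it vanishes for $-\eta\le\lambda\le0$. For $\lambda>0$ it equals $e_\rho(\lambda)$ if $\rho<\frac12$, and $\lim_{\rho\uparrow1/2}e_\rho(\lambda)$ at half filling.
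\end{corollary}

\section{The arc of Bethe roots}\label{sec:arc}

For the q-Hahn process $p(-\bar v)=-\overline{p(v)}$. The reflection $\om\to-\omb$ therefore preserves $\rho$, reverses $h$ and replaces $F(v)$ by $-\overline{F(-\bar v)}$. It is thus enough to consider $r\le0$ in both models.

We regard a function on the line $v=r+i\theta$ as a function of $\theta\in(-\pi,\pi)$. The subscripts $1$ and $2$ denote its restrictions to $|\theta|\le b$ and $|\theta|>b$, extended by zero, and $\langle\cdot\rangle$ is the mean over $\theta$. Let
\begin{equation}
\Pi_t(\theta)=\frac{\sinh t}{\cosh t-\cos\theta}\,,\qquad t>0\,,
\end{equation}
and use the same symbol for convolution on the circle with the measure $d\theta/2\pi$. The operator $\Pi_t$ multiplies $e^{il\theta}$ by $e^{-t|l|}$, and on the line we have $K_Sf=\Pi_\eta f_1$. We abbreviate
\begin{equation}
V=\re F\,,\qquad R=\re\sigma\,,\qquad \ell_x(\theta)=\re p(x+i\theta)\,.
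\end{equation}
An integration by parts in \eqref{eq:F} gives
\begin{equation}\label{eq:Fint}
F=p-h+\frac\rho2\big[\Theta(\cdot-\om)+\Theta(\cdot-\omb)\big]+K_SF\,.
\end{equation}
Since $\Theta(i\theta)$ is imaginary, on the line we obtain
\begin{equation}\label{eq:line}
V=\ell_r-h+\Pi_\eta V_1\,,\qquad R=\re p'+\Pi_\eta R_1\,,
\end{equation}
and by taking means
\begin{equation}\label{eq:means}
\langle V_2\rangle=\langle\ell_r\rangle-h\,,\qquad\langle R_2\rangle=\langle\re p'\rangle\,.
\end{equation}
Moreover $V(\om)=0$ gives $h=\ell_r\dr(\om)/\tau(\om)$. So $h$ is an average of $\ell_r$ over $S$ with positive weights.

\subsection{Moving the endpoint}

\begin{lemma}\label{lem:var}
Let $\zeta=\tau(\om)\ge1$, which depends only on $b$. There is a symmetric probability measure $\nu$ on $S$ such that, under a variation of $\om$ at fixed $v$,
\begin{align}
dF(v)&=-\big(1+K_S\tau(v)\big)\,dh+d\rho\int\Theta(v-v')\,d\nu(v')\,,\label{eq:dF}\\
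\sigma(\om)\,d\om&=\zeta\,dh+\frac{i\pi}\zeta\,d\rho\,.\label{eq:dom}
\end{align}
Furthermore $\partial e/\partial h=j$ at fixed $\rho$.
\end{lemma}

\begin{proof}
Differentiate \eqref{eq:Fint}. The terms containing $d\om$ and $d\omb$ cancel, because $F(\om)=-F(\omb)=i\pi\rho$. Hence $dF=-\tau\,dh+\chi\,d\rho$, where $\chi=\frac12[\Theta(\cdot-\om)+\Theta(\cdot-\omb)]\dr$ is odd and imaginary on $S$.

Integrating $K_S\chi$ by parts gives $\chi=\int\Theta(\cdot-v')\,d\nu(v')$. Here $\nu$ consists of $\chi'\,dv/2\pi i$ and of two atoms of weight $\kappa=\frac12-\chi(\om)/2\pi i$ at the endpoints, so its total mass is one. Differentiation in $v$ gives $\chi'=\kappa\,[K(\cdot-\om)+K(\cdot-\omb)]\dr$. By the symmetry of the kernel, $\frac1{2\pi i}\int_SK(\cdot-\om)\dr dv=\zeta-1$. The total mass is therefore $2\kappa\zeta$. It follows that $\kappa=1/2\zeta$ and $\nu\ge0$.

Equation \eqref{eq:dom} is the differential of $F(\om)=i\pi\rho$. For the last claim, differentiate $e=\frac\rho2[\varepsilon(\om)+\varepsilon(\omb)]-\frac1{2\pi i}\int_S\varepsilon'F\,dv$. The endpoint terms cancel again.
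\end{proof}

The relation $2\kappa\zeta=1$ is a form of the dressed charge identity of \cite{KS}. In components, \eqref{eq:dom} reads
\begin{equation}\label{eq:CR}
\pi\,\partial_b\rho=\zeta^2\partial_rh=\zeta\re\sigma(\om)\,,\qquad \pi\,\partial_r\rho=-\zeta^2\partial_bh=\zeta\im\sigma(\om)\,.
\end{equation}
Systems of this Cauchy--Riemann type are familiar from the theory of limit shapes \cite{RS,KP}. We use it to obtain signs.

\begin{lemma}\label{lem:signs}
Let $r<0$.
\begin{enumerate}
\item[(a)] $\im\sigma(r+i\theta)>0$ for $0<\theta<\pi$. Hence $V>0$ for $|\theta|<b$ and $V<0$ for $|\theta|>b$.
\item[(b)] $\re\sigma(\om)>0$. Hence $\partial_rh$, $\partial_r\rho$ and $\partial_b\rho$ are positive.
\item[(c)] $R>0$ on $S$, and $\Sigma(\theta):=\int_b^\theta R\,d\theta'\ge0$ for $b\le\theta<\pi$.
\end{enumerate}
For the q-Hahn process at $r=0$ one has $h=0$, $V=0$ on the line, and $\sigma>0$ on $S$.
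\end{lemma}

\begin{proof}
(a) For the two models,
\[
p'=\frac{\sinh h_0}{\cosh h_0+\cosh v}\qquad\text{and}\qquad p'=\frac{1-\gamma}{e^{-v}+\gamma e^v-1-\gamma}\,.
\]
In both cases $\im p'>0$ for $r<0$ and $0<\theta<\pi$. On odd functions $\Pi_\eta$ acts with the kernel $\Pi_\eta(\theta-\theta')-\Pi_\eta(\theta+\theta')$, which is positive on $(0,\pi)^2$. So $\im\sigma>0$. Now use $\partial_\theta V=-\im\sigma$ and $V(\om)=0$. At $r=0$ the function $p'$ is positive and $\ell_0=0$, which gives the last sentence of the lemma.

(b) For the ASEP, $\re p'=(1-\Pi_\eta)w$ with $w=\re\frac u{1-u}+\text{const}$. This function decreases strictly in $|\theta|$, and we choose the constant so that $w(b)=0$. On $S$ we get $(1-K_S)(R-w)=-\Pi_\eta w_2>0$. Hence $R>w\ge0$ there.

For the q-Hahn process we use the equation
\begin{equation}\label{eq:ell}
\partial_r(\zeta^2\partial_rh)+\partial_b(\zeta^2\partial_bh)=0
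\end{equation}
on the whole strip, which follows from \eqref{eq:CR}. Since $h$ is an average of $\ell_r$, we have $h\to p(r)$ as $b\to0$, and $h\to\pm h_0$ uniformly as $r\to\pm\infty$. For $r\le0$ we have $h\le0$ and $\langle\ell_r\rangle=\max(r,-h_0)$. Thus (a), \eqref{eq:line} and \eqref{eq:means} give
\begin{equation}
0\le h-\max(r,-h_0)=-\langle V_2\rangle\le-\langle(\ell_r)_2\rangle\,.
\end{equation}
The right side tends to zero as $b\to\pi$, uniformly in $r\le0$, because $\ell_r$ has at worst a logarithmic singularity. So $h$ extends continuously to the closed strip, and both boundary functions are non-decreasing in $r$.

For $\delta>0$ the difference $h(r+\delta,b)-h(r,b)$ solves \eqref{eq:ell}, is non-negative on the boundary and vanishes at infinity. By the maximum principle it is non-negative. Then $\partial_rh$ is a non-negative solution of \eqref{eq:ell} that is not identically zero, so it is strictly positive. Now apply \eqref{eq:CR}.

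(c) Keep $r$ and $\theta\in[0,\pi)$ fixed and vary $b$. The coefficient of $dh$ in \eqref{eq:dF} is real on the line. With $\Theta(i\theta)=i\vartheta(\theta)$ we therefore have
\begin{equation}
\partial_b\im F(r+i\theta)=\partial_b\rho\int\vartheta(\theta-\theta')\,d\nu(\theta')\,.
\end{equation}
The integral has a positive $\theta$-derivative, and it equals $\pi$ at $\theta=\pi$. As $R=\partial_\theta\im F$, it follows that $R(\theta)$ increases with $b$. It is positive at $b=\theta$ by (b), and hence for $b\ge\theta$. (For $\theta=0$, start from $p'(r)>0$ at $b=0$.) It also follows that $\Sigma(\theta)=\im F(r+i\theta)-\pi\rho$ decreases with $b$. Since it vanishes at $b=\theta$, it is non-negative for $b\le\theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
By \eqref{eq:dom} we have $dh\wedge d\rho=\pi^{-1}|\sigma(\om)|^2\,dr\wedge db\neq0$. It remains to check bijectivity.

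For the q-Hahn process, $h$ increases from $-h_0$ to $h_0$ on each horizontal line. So each level set of $h$ is a graph $r(b)$, along which $\rho$ is strictly increasing. As $b\to0$ the function $r(b)$ stays bounded and $\rho\to0$. As $b\to\pi$ we have $r(b)\to h$, so $p'$ is bounded on the line and $\langle\re p'\rangle=1$. By \eqref{eq:line}, \eqref{eq:means} and $R_1\ge0$,
\[
1=\langle R_2\rangle\le(1-b/\pi)\big(\sup\re p'+\rho\,\Pi_\eta(0)\big)\,,
\]
which forces $\rho\to\infty$.

For the ASEP, $\re p'=\frac12(1-\Pi_\eta)\Pi_{-r}(\theta)$. The symmetry of the kernel gives $\rho=\langle\tau_1\re p'\rangle=\frac12\big(\Pi_{-r}(1-\Pi_\eta)\tau_1\big)(0)$. The function $(1-\Pi_\eta)\tau_1$ has mean zero and equals one on $S$. So $\rho$ increases from $0$ to $\frac12$ on each horizontal line. Each level set of $\rho$ is therefore a graph $r(b)$, along which $h$ is strictly decreasing. As $b\to0$ we must have $r(b)\to0$, so $\ell_r\to\infty$ on $S$ and $h\to\infty$. Finally $\langle\ell_r\rangle=0$ gives $0<h=-\langle V_2\rangle\le\langle(h-\ell_r)_2\rangle$, so $h\to0$ as $b\to\pi$.
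\end{proof}

\subsection{The counting function beyond the first pole}

In the next two subsections $r<0$. Let $W(v)$ be the real part of the right side of \eqref{eq:Fint}. It is defined for $\re v\le r$, $|\im v|<\pi$, $v\notin S-\eta$, and does not depend on the branch of $\Theta$. It agrees with $V$ for $\re v>r-\eta$. For $x<0$ we have
\begin{equation}\label{eq:kernels}
\begin{split}
\re K(x+i\theta)&=\tfrac12\big[\sgn(\eta+x)\Pi_{|\eta+x|}(\theta)+\Pi_{\eta-x}(\theta)\big]\,,\\
\re\Theta(x+i\theta)&=-\tfrac12\int_{|\eta+x|}^{\eta-x}\Pi_t(\theta)\,dt<0\,.
\end{split}
\end{equation}
Write $\sigma=R-i\partial_\theta V$ in \eqref{eq:F} and integrate the second term by parts. This gives
\begin{equation}\label{eq:W}
W(r+x+i\,\cdot)=\ell_{r+x}-h-\frac12\int_{|\eta+x|}^{\eta-x}\Pi_tR_1\,dt+\frac12\big[\sgn(\eta+x)\Pi_{|\eta+x|}+\Pi_{\eta-x}\big]V_1\,.
\end{equation}
The function $V_1$ is continuous on the circle. So $W$ has continuous boundary values on both sides of $S-\eta$, which differ by $V_1$, and it is continuous at the ends of this cut. On the cut we define $W$ as the limit from the left. The following lemma is the main estimate of the paper.

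\begin{lemma}\label{lem:key}
$W<0$ on the rays $\{\re v<r,\ \im v=\pm b\}$ and on the half-strip $\{\re v\le r-\eta,\ |\im v|\le b\}$.
\end{lemma}

\begin{proof}
\emph{The rays.} Fix $v$ with $\im v=b$. Move the endpoint horizontally to the right, from $v$ to $\om$. Initially $W(v)=0$. The computation of Lemma~\ref{lem:var} applies to $W$ off the cut and gives
\begin{equation}
dW(v)=-\big(1+\re K_S\tau(v)\big)\,dh+d\rho\int\re\Theta(v-v')\,d\nu(v')\,.
\end{equation}
Both $h$ and $\rho$ increase along the path, and $\re\Theta<0$. So it suffices to show $1+\re K_S\tau(v)>0$. To the right of the cut this follows from $\re K>0$. At a distance $t$ to its left, \eqref{eq:kernels} gives
\[
\re K_S\tau=-\tfrac12\Pi_t(1+\Pi_\eta)(1-\Pi_\eta)\tau_1>-1\,,
\]
because $(1-\Pi_\eta)\tau_1$ equals one on $S$ and is negative elsewhere. Thus $W(v)$ decreases strictly, apart from one point of the path at which it is continuous. The other ray follows by symmetry.

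\emph{The cut.} Let $W_*(\theta)=W(r-\eta+i\theta)$ with $|\theta|<b$. For the q-Hahn process put $d=r+h_0$ and assume first that $d\neq0$. By \eqref{eq:W},
\[
2W_*=2\ell_{r-\eta}-2h-\int_0^{2\eta}\Pi_tR_1\,dt-(1-\Pi_\eta^2)V_1\,.
\]
From \eqref{eq:line} we have $(1-\Pi_\eta)V_1=\ell_r-h-V_2$ and $(1+\Pi_\eta)R_1=2R_1+R_2-\re p'$. Inserting these relations gives
\begin{equation}\label{eq:star}
2W_*=J+(1+\Pi_\eta)V_2-2\int_0^\eta\Pi_tR_1\,dt-\int_0^\eta\Pi_tR_2\,dt\,,
\end{equation}
where
\[
J=2\ell_{r-\eta}-(1+\Pi_\eta)\ell_r+\int_0^\eta\Pi_t\re p'\,dt\,.
\]
The expression $J$ is linear in $p$ and vanishes for $p=u^l$ with $l\ge0$. So $J=0$ unless the zero $u=-a$ of the q-Hahn momentum lies in the disc $|u|<e^r$, that is, unless $d>0$. In that case only $\log(u+a)$ contributes. For this term
\[
\ell_x=\max(x,-h_0)-L(|x+h_0|)\,,\qquad L(t)=\tfrac12\int_t^\infty\big(\Pi_{t'}(\theta-\pi)-1\big)dt'\,,
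\]
and $\re p'=\frac12(1+\Pi_d(\theta-\pi))$. The semigroup property then yields $J=\int_d^{|\eta-d|}\Pi_t(\theta-\pi)\,dt$. Note that $\langle\re p'\rangle$ equals one in this case and zero otherwise. In all cases, therefore,
\begin{equation}\label{eq:J}
J\le\langle\re p'\rangle\int_0^\eta\Pi_t(\theta-\pi)\,dt\,.
\end{equation}

The last integral in \eqref{eq:star} equals $\frac1{2\pi}\int_b^\pi k(\theta')R(\theta')\,d\theta'$, with
\[
k(\theta')=\int_0^\eta\big[\Pi_t(\theta-\theta')+\Pi_t(\theta+\theta')\big]dt=\log\Big(1+(C-1)\frac{C+1-2cc'}{(c-c')^2}\Big)\,.
\]
Here $C=\cosh\eta$, $c=\cos\theta$ and $c'=\cos\theta'<c$. The derivative of the last fraction with respect to $c'$ is $2(C+1-c^2-cc')/(c-c')^3>0$. So $k$ decreases on $[b,\pi]$. We now integrate by parts. By Lemma~\ref{lem:signs}(c) we have $\Sigma\ge0$, and $\Sigma(\pi)=\pi\langle\re p'\rangle$ by \eqref{eq:means}. Hence
\[
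\int_0^\eta\Pi_tR_2\,dt\ \ge\ \frac{k(\pi)\Sigma(\pi)}{2\pi}=\langle\re p'\rangle\int_0^\eta\Pi_t(\theta-\pi)\,dt\ \ge\ J\,.
\]
Since $V_2\le0$, equation \eqref{eq:star} gives
\begin{equation}
W_*\le-\int_0^\eta\Pi_tR_1\,dt<0\,.
\end{equation}
The first inequality extends by continuity to $d=0$.

\emph{The half-strip.} There $W$ is harmonic, and we have shown that it is negative on the boundary. By \eqref{eq:W} it tends to $\log z(0)-h-\rho\eta<0$ as $\re v\to-\infty$. The maximum principle completes the proof.
\end{proof}

\subsection{Construction of the arc}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
For $r=0$ take $\Gamma=S$. For $r<0$ let $\Omega=\{\re v<r,\ |\im v|<b\}$. When $v$ crosses $S-\eta$ from the right, the pole $v'=v+\eta$ of the kernel crosses $S$. By the Plemelj formula, $F$ continues analytically to $\Omega$, with
\begin{equation}\label{eq:cont}
V(v)=W(v)+V(v+\eta)\qquad\text{for }\re v\le r-\eta\,.
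\end{equation}
The function $V$ is continuous on $\bar\Omega$. Lemma~\ref{lem:key} now gives
\begin{equation}\label{eq:shift}
V(v-\eta)<V(v)\qquad\text{for all }v\in\bar\Omega\,.
\end{equation}
It also shows that $V<0$ on the two open rays and that $V\to-\infty$ as $\re v\to-\infty$. On the open segment $S$ we have $V>0$.

By the maximum principle, every component of $D=\{v\in\Omega:V>0\}$ borders on the open segment. So $D$ is bounded and connected. Likewise every component of $\{V<0\}$ borders on a ray or is unbounded, so this set is connected too.

Suppose that $\sigma$ vanished at a zero of $V$ in $\Omega$. At least four sectors of alternating sign would meet there. A closed curve through this point, otherwise contained in $D$, would separate two negative sectors. This is impossible.

Hence the zero set of $V$ in $\Omega$ is a smooth curve. It has no closed components, by the maximum principle, and it can reach the boundary only at $\om$ and $\omb$. At these points $F$ is analytic with $F'\neq0$, so exactly one branch ends at each. The zero set is therefore a single analytic arc $\Gamma$ from $\omb$ to $\om$. Along it $F$ is imaginary and $F'\ne0$. Finally \eqref{eq:shift} shows that $\Gamma-\eta$ does not meet $\bar D\supset\Gamma$.
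\end{proof}

We parametrise $\Gamma$ by $F(v(\xi))=2\pi i\xi$ with $|\xi|\le\rho/2$. Then $v(\xi)$ solves $v'=2\pi i/\sigma(v)$ with $v(\rho/2)=\om$. Near $\Gamma$ the continued function $\sigma$ is a finite sum of Cauchy integrals and is jointly continuous in $v$ and $\om$. So $v(\xi)$ depends continuously on $\om\in\mathcal S$, also across $r=0$.

\begin{lemma}\label{lem:contour}
The operator $1-K_\Gamma$ is invertible on $C(\Gamma)$. If $g$ is analytic near $\bar D$, then $(1-K_\Gamma)^{-1}g$ is the analytic continuation of $g\dr$. Moreover, for $v$ near $\Gamma$,
\begin{equation}\label{eq:FGamma}
F(v)=p(v)-h+\int_{-\rho/2}^{\rho/2}\Theta\big(v-v(\xi)\big)\,d\xi\,.
\end{equation}
\end{lemma}

\begin{proof}
The kernel is continuous on $\Gamma\times\Gamma$, so $K_\Gamma$ is compact. Let $f\in C(\Gamma)$ solve $f=g+K_\Gamma f$. The right side extends $f$ analytically to a neighbourhood of $\Gamma$. On $\bar D$ the function $K_\Gamma f$ is analytic except across $\Gamma+\eta$, since $\Gamma-\eta$ misses $\bar D$. The endpoints of $\Gamma+\eta$ lie outside $\bar D$. We extend $f$ by
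\begin{equation}\label{eq:rec}
f(v)=g(v)+K_\Gamma f(v)+\mathbf 1_{\{v-\eta\in D\}}\,f(v-\eta)\,.
\end{equation}
This recursion is finite because $D$ is bounded. Its last term cancels the jump across $\Gamma+\eta$, so $f$ is analytic near $\bar D$.

For $v\in S$ we move the contour from $\Gamma$ to $S$. The only pole that can be crossed is $v'=v-\eta$, and its residue is the last term of \eqref{eq:rec}. Hence $f=g+K_Sf$ on $S$, that is, $f=g\dr$. The case $g=0$ shows injectivity, and the Fredholm alternative gives invertibility.

For $g=p'$ we obtain $\sigma=p'+K_\Gamma\sigma$, which is the derivative of \eqref{eq:FGamma}. At $v=\om$ equation \eqref{eq:FGamma} follows from \eqref{eq:F} by Cauchy's theorem, because $\om\pm\eta\notin\bar D$.
\end{proof}

\section{From the arc to the finite chain}\label{sec:fin}

We now prove Theorem~\ref{thm:main}(iii). Enlarge the compact set to a rectangle in $\mathcal T$. For the q-Hahn process let it meet the line $h=0$. For the ASEP let it meet the line $h=h_1$, where $h_1$ is the large constant chosen in Section~\ref{sec:perron}. All estimates are uniform on this rectangle.

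\subsection{Solving the Bethe equations}\label{sec:solve}

Put $v_j^0=v(\xi_j)$, and let $G_j(v_1,\dots,v_n)$ be the left side of \eqref{eq:bae} minus the right side. We use the supremum norm on $\mathbb C^n$. As $\Gamma$ avoids $\Gamma\pm\eta$, the map $G$ is analytic on a ball of fixed radius around $v^0$, with second derivatives bounded independently of $N$.

The $\xi_j$ are the midpoints of a partition of $[-\rho/2,\rho/2]$ into intervals of length $1/N$. For $f$ analytic near $\Gamma$, the Euler--Maclaurin formula gives
\begin{equation}\label{eq:EM}
\frac1N\sum_jf(v_j^0)=\frac1{2\pi i}\int_\Gamma f\sigma\,dv-\frac{\pi i}{12N^2}\Big[\frac{f'}\sigma\Big]_{\omb}^{\om}+O(N^{-4})\,.
\end{equation}
Together with \eqref{eq:FGamma} this yields
\begin{equation}\label{eq:res}
G_j(v^0)=N^{-2}g(v_j^0)+O(N^{-4})\,,\qquad g(v)=\frac{\pi i}{12}\Big[\frac{K(v-v')}{\sigma(v')}\Big]_{v'=\omb}^{v'=\om}\,.
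\end{equation}
The derivative of $G$ at $v^0$ acts as
\begin{equation}\label{eq:DG}
(DG\,\delta)_j=\big(\sigma(v_j^0)+O(N^{-2})\big)\delta_j-\frac1N\sum_lK(v_j^0-v_l^0)\,\delta_l\,.
\end{equation}

We claim that its inverse is bounded uniformly for large $N$. Otherwise there is a sequence with $N\to\infty$, convergent $\om$, $\|\delta\|=1$ and $\|DG\,\delta\|\to0$. The functions $f_N(v)=\frac1N\sum_lK(v-v_l^0)\delta_l$ are analytic and uniformly bounded near the limiting arc. A subsequence converges uniformly to some $f$. By \eqref{eq:DG}, $\delta_j=f(v_j^0)/\sigma(v_j^0)+o(1)$. Hence $f\ne0$ and $f=K_\Gamma f$, which contradicts Lemma~\ref{lem:contour}.

The map $v\mapsto v-DG(v^0)^{-1}G(v)$ is now a contraction on a ball of fixed radius around $v^0$. So $G$ has exactly one zero in this ball, at distance $O(N^{-2})$ from $v^0$. The $v_j^0$ are separated by at least $\mathrm{const}/N$ and satisfy $|\im v_j^0|\le b<\pi$, so the $u_j$ are distinct. By uniqueness and the implicit function theorem, the solution is real-analytic in $h$ for fixed $N$ and $n$.

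To expand the eigenvalue, let $y=-(1-K_\Gamma)^{-1}g$. By \eqref{eq:res} and \eqref{eq:DG}, the points $v_j^0+N^{-2}y(v_j^0)/\sigma(v_j^0)$ solve \eqref{eq:bae} up to $O(N^{-4})$. They therefore agree with the $v_j$ to that order. Using \eqref{eq:EM} and deforming $\Gamma$ to $S$ in the leading term, we find
\[
\frac1N\sum_j\varepsilon(v_j)=e(\om)-\frac{\pi i}{12N^2}\Big[\frac{\varepsilon'}\sigma\Big]_{\omb}^\om+\frac{1}{2\pi iN^2}\int_\Gamma\varepsilon'y\,dv+O(N^{-4})\,.
\]
The symmetry of the kernel and Lemma~\ref{lem:contour} give
\[
\frac1{2\pi i}\int_\Gamma\varepsilon'y\,dv=-\frac{\pi i}{12}\Big[\frac{(\varepsilon')\dr-\varepsilon'}{\sigma}\Big]_{\omb}^\om\,.
\]
This proves the second equality in \eqref{eq:E}.

\subsection{Identification with the Perron eigenvalue}\label{sec:perron}

Fix $N$ and $n$. Both sides of $E_{N,n}=\sum_j\varepsilon(v_j)$ are real-analytic in $h$, so it suffices to prove this equality on some open interval. We reach a free fermion point by analytic continuation, a device also used in \cite{YY,DKKMT}.

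\paragraph{q-Hahn process.} At $h=0$, uniqueness and the symmetry $v\to-\bar v$ show that $v_j=i\theta_j$ with real $\theta_j$. For real $\theta_j$, the equations \eqref{eq:bae} are the critical point equations of the Yang--Yang function \cite{YY2}. Its Hessian is bounded below by a positive constant, since $p'>0$ and $K>0$ on the imaginary axis.

The same is true after replacing $(a,\gamma)$ by $(ta,t\gamma)$ with $0\le t\le1$. So there is a unique real solution for each $t$, and it extends analytically in $(t,h)$ to a neighbourhood of $[0,1]\times\{0\}$.

At $t=h=0$ we have $\theta_j=2\pi N\xi_j/(N+n)$ and $z_j=u_j$. The function \eqref{eq:psi} is then a non-zero multiple of
\[
\det\big(e^{i\theta_j(x_l+l)}\big)_{j,l}\ \propto\ \prod_{l<l'}\sin\frac{\pi(x_{l'}-x_l+l'-l)}{N+n}>0\,.
\]
The matrix $c_+Q_++c_-Q_-$ is analytic in $(t,h)$ and is still irreducible at $t=0$, where it moves single particles. By Lemma~\ref{lem:bethe}, its Perron eigenvalue at $t=h=0$ is $\sum_j(c_+z_j+c_-z_j^{-1})$.

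The Perron eigenvalue is simple and $\psi$ stays non-zero nearby, so this identity holds for all small $t\ge0$ and $h$. By analyticity it holds near $t=1$, $h=0$. In view of \eqref{eq:LQ}, this is the required statement.

\paragraph{ASEP.} For large $\re y$ we have $p^{-1}(y)=\log\frac{e^y-1}{e^y-\gamma}=-(1-\gamma)e^{-y}+O(e^{-2y})$. In the variables $y_j=p(v_j)-h$ the Bethe equations read
\begin{equation}\label{eq:y}
y_j=2\pi i\xi_j-\frac1N\sum_l\Theta\big(p^{-1}(h+y_j)-p^{-1}(h+y_l)\big)\,.
\end{equation}
For $h\ge h_1$, with $h_1$ large and independent of $N$, the right side is a contraction on $\max_j|y_j|\le4$. Its fixed point is analytic in $h$ and satisfies $y_j=2\pi i\xi_j+O(e^{-h})$.

We check that this is the solution of Section~\ref{sec:solve}. The same contraction, with the sum replaced by an integral, produces an analytic arc
\[
v(\xi)=-(1-\gamma)e^{-h-2\pi i\xi}\big(1+O(e^{-h})\big)\,,\qquad|\xi|\le\rho/2\,,
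\]
on which the right side of \eqref{eq:FGamma} equals $2\pi i\xi$. As $\rho$ stays away from $\frac12$, this small arc lies in $\re v<0$ for large $h_1$. It can thus be deformed into the segment between its endpoints without meeting a singularity. So its endpoint has the parameters $(\rho,h)$, and by Theorem~\ref{thm:main}(i) the arc is $\Gamma$. At $h=h_1$ the solution of Section~\ref{sec:solve} therefore satisfies $|y_j|\le4$, and it is the fixed point of \eqref{eq:y}.

Now let $h\to\infty$. Then $u_j\to1$, and after normalisation $\psi$ tends to
\[
\det\big(e^{2\pi i\xi_jx_l}\big)_{j,l}\ \propto\ \prod_{l<l'}\sin\frac{\pi(x_{l'}-x_l)}N>0\,.
\]
This is the Perron vector of the irreducible matrix $\lim e^{-h}\mathcal L_h$. Hence $\sum_j\varepsilon(v_j)$ is the Perron eigenvalue for large $h$. This completes the proof of Theorem~\ref{thm:main}.\qed

\subsection{Proof of the corollaries}

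We use that the Perron eigenvalue of a principal submatrix is a lower bound for that of the full matrix.

\begin{proof}[Proof of Corollary~\ref{cor:qhahn}]
For $0<\lambda<2h_0$ the convergence is Theorem~\ref{thm:main}. Next restrict $\mathcal L_\lambda$ to the configurations with all particles on one site. Since $\phi(n,n)\ge(\gamma;\gamma)_\infty>0$, this gives
\[
E_{N,n}(\lambda)\ge\mu^{-1}(\gamma;\gamma)_\infty\big(c_+(\mu e^\lambda)^n+c_-e^{-\lambda n}\big)-\mathrm{const}\cdot n\,,
\]
which grows exponentially for $\lambda\notin[0,2h_0]$.

The convex functions $E_{N,n}/N$ thus converge on a dense set, and the limit is finite on an interval and infinite outside its closure. Their Legendre transforms then converge everywhere \cite[Theorems 7.17 and 11.34]{RW}, which is \eqref{eq:I}. The parametric form follows from the convexity of $e_\rho$ and from $\partial e/\partial h=j$. The last claim follows from $e_\rho(0+)=0$ and $e_\rho'(0+)=\bar\jmath$, which we prove in Section~\ref{sec:lim}.
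\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:asep}]
The two symmetries hold for finite $N$, by reflection and by the exchange of particles and holes. They give $E_{N,n}(-\eta)=E_{N,n}(0)=0$. By convexity $E_{N,n}\le0$ on $[-\eta,0]$. The diagonal entry of a single cluster gives $E_{N,n}\ge-2$. So only $\lambda>0$ at half filling remains.

The eigenvalue $E_{N,n}$ is also the Perron eigenvalue for the process of the $n$ gaps between particles. Restrict the gap process on $N+1$ sites to the states whose first gap is positive. This gives the matrix for $N$ sites, with the diagonal lowered by at most $2$. So $E_{N+1,n}\ge E_{N,n}-2$, and by symmetry $E_{N+1,n+1}\ge E_{N,n}-2$.

Adding $\delta N$ holes therefore gives an upper bound on $E_{N,n}$, and removing $\delta N$ particles with their sites gives a lower bound. Both bounds refer to densities below $\frac12$ and have an error $2\delta N$. Let $N\to\infty$ and then $\delta\to0$. We obtain
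\[
\limsup_{\rho\uparrow1/2}e_\rho(\lambda)\le\liminf_{N\to\infty}\frac{E_{N,n}}N\le\limsup_{N\to\infty}\frac{E_{N,n}}N\le\liminf_{\rho\uparrow1/2}e_\rho(\lambda)\,.\qedhere
\]
\end{proof}

\section{Limiting cases}\label{sec:lim}

\paragraph{Stochastic point.}
Consider the q-Hahn process with $x=e^r/a<1$ and let $b\to\pi$, so that $\lambda\to0$. Let $f$ be analytic in the disc $|u|\le e^r$ with $f(0)=0$, and put $\hat f(u)=\sum_{k\ge0}f(\gamma^ku)$. Then $(1-\Pi_\eta)\hat f=f$, and hence on $S$
\[
f\dr=\hat f-(1-K_S)^{-1}\Pi_\eta\hat f_2\,.
\]
The last term is an average of $\hat f$ over $|\theta|>b$, because $(1-K_S)^{-1}\Pi_\eta1_2=1$. So $f\dr\to\hat f-\hat f(-ax)$ uniformly, and locally uniformly in $x$.

We apply this to $f=p'$ and $f=\varepsilon'$, noting that $j=\frac1{2\pi i}\int_S(\varepsilon')\dr dv$. Since $\varepsilon$ vanishes at $u=0$, we get $e\to0$. The density and the current tend to
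\begin{equation}\label{eq:stat}
\bar\rho(x)=\sum_{k\ge1}\frac{1-\mu^k}{1-\gamma^k}\,x^k\,,\qquad \bar\jmath(x)=\frac1\mu\sum_{k\ge1}\frac{c_+\mu^k-c_-}{1-\gamma^k}\,k\,x^k\,.
\end{equation}
These are the density and the current of the stationary product measure with weights $x^m(\mu;\gamma)_m/(\gamma;\gamma)_m$.

The function $\bar\rho$ is an increasing bijection from $(0,1)$ to $(0,\infty)$, and $\partial_r\rho>0$ for $r<0$. So the level curve $\rho(\om)=\rho$ ends at the point with $\bar\rho(x)=\rho$. This proves $e_\rho(0+)=0$ and $e_\rho'(0+)=\bar\jmath$.

\paragraph{Periodic spin chain.}
At $h=0$ we have $r=0$ and $\Gamma=S$. For $c_\pm=1$, equation \eqref{eq:E} gives minus the ground state energy of the periodic non-compact XXZ chain at any magnon density.

\paragraph{Decoupled equations.}
Putting $\gamma=0$ in the formulas for the ASEP gives $K=1$ and $F=\rho v-\log(1-e^v)+\mathrm{const}$. The arc becomes part of the Cassini oval $|u|^\rho=\mathrm{const}\cdot|1-u|$, as is known for the totally asymmetric process and the five-vertex model \cite{GS,dGKW}.

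\section{Conclusion}\label{sec:conc}

We have solved the twisted Bethe equations for the leading state of the non-compact XXZ chain and of the ASEP in the thermodynamic limit. This gives the large deviations of the current at all values of order one per site. The roots lie on a curved arc, but density, twist, eigenvalue and current are all computed on the straight segment with the same endpoints.

Our estimates are uniform only on compact subsets of $\mathcal T$. They do not cover the window in which $\lambda\to0$ together with $N\to\infty$, where the arc closes and the Derrida--Lebowitz function \cite{DL,LK} appears. For the ASEP at half filling we obtain the limit of the eigenvalue, but not the positions of the roots.

Since $1-K_\Gamma$ is invertible, the same method should give the low-lying excitations, which differ by quantum numbers near the endpoints. It would also be interesting to extend the argument to the six-vertex model with $\Delta<1$, and to the nested Bethe equations of the higher rank chains proposed in \cite{Frassek}.

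\appendix
\section{Verification of the Bethe ansatz}\label{app}

We prove Lemma~\ref{lem:bethe}, following \cite{Pov}. Formula \eqref{eq:psi} defines $\Psi$ on all of $\mathbb Z^n$, and $\sum_i\Psi(x\pm e_i)=\sum_jz_j^{\pm1}\Psi(x)$. Exponentiating \eqref{eq:bae} gives
\[
z_j^N\prod_{l\ne j}\frac{u_j-\gamma u_l}{u_l-\gamma u_j}=(-1)^{n-1}e^{hN}\,.
\]
This implies $\Psi(x_2,\dots,x_n,x_1+N)=e^{hN}\Psi(x)$, so $\psi$ is defined on the ring.

If $x_i=x_{i+1}$, then inserting the factor $u_{\pi(i)}-\gamma u_{\pi(i+1)}$ into \eqref{eq:psi} gives zero by antisymmetry. For the ASEP we have
\[
z_1z_2+\gamma-(1+\gamma)z_2=\frac{(1-\gamma)(u_1-\gamma u_2)}{(1-u_1)(1-u_2)}\,.
\]
So $\Psi$ satisfies the usual contact condition, and $z+\gamma/z-1-\gamma=\varepsilon$.

For the q-Hahn process, encode the values of $\Psi$ by words in letters $A$ and $B$, which stand for a coordinate equal to $y$ and to $y+1$. Since $u=(z-a)/(1-az)$, the vanishing above is the relation
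\[
YX=\gamma XY\,,\qquad X=A-aB\,,\qquad Y=B-aA\,.
\]
It implies Povolotsky's quantum binomial formula
\begin{equation}\label{eq:bin}
(X+tY)^m=(1-\mu)^m\sum_{k=0}^m\frac{(\gamma;\gamma)_m}{(\gamma;\gamma)_k(\gamma;\gamma)_{m-k}}\,\frac{t^k(a/t;\gamma)_k(at;\gamma)_{m-k}}{(\mu;\gamma)_m}\,A^{m-k}B^k\,.
\end{equation}
To see this, write $Y=-Xw$ with $wX=\gamma Xw$. Then $(X+tY)^m=X^m(tw;\gamma)_m$ and
\[
(1-\mu)^mA^{m-k}B^k=X^m\,a^k(w/a;\gamma)_k(a\gamma^kw;\gamma)_{m-k}\,,
\]
so that \eqref{eq:bin} is the q-Pfaff--Saalsch\"utz sum \cite[(II.12)]{GR}. Differentiating \eqref{eq:bin} at $t=a$ gives
\[
\sum_{i=1}^mA^{i-1}BA^{m-i}=a\big[m-(1-\mu)\alpha(m)\big]A^m+(1-\mu)\sum_{k=1}^ma^{k-1}\phi(m,k)\,A^{m-k}B^k\,.
\]
Applying this to each occupied site yields $Q_+\psi=\sum_jz_j\psi$. The relation between $A$ and $B$ is invariant under exchanging the letters and reversing all words, which gives the statement for $Q_-$. The eigenvalue of $\mathcal L_\lambda$ follows from \eqref{eq:LQ}.

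\end{document}
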